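\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\de}{\,\mathrm d}
\newcommand{\Lie}{\mathcal L}
\newcommand{\mql}{\mathfrak m_{\mathrm{QL}}}
\newcommand{\miso}{\mathfrak m_{\mathrm{iso}}}

\begin{document}
\title[Positive mass, isoperimetry and rigidity in every dimension]{Positive mass, isoperimetry and rigidity for continuous metrics in every dimension}
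\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove quasi-local isoperimetric positive mass theorems for continuous metrics with nonnegative scalar curvature in the approximate sense. They hold in every dimension, for sets of prescribed volume, and with strict inequality unless the metric is flat. This extends the three-dimensional results of Antonelli, Fogagnolo, Nardulli and Pozzetta, answers their rigidity question, and solves their existence problem for isoperimetric sets of every volume. We also show that Huisken's isoperimetric mass is positive for every nonflat uniformly small perturbation of $\R^n$, $n\ge3$, with nonnegative scalar curvature. The proof is an improvement of flatness along the Ricci flow, driven by a coercive second variation formula.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
By the positive mass theorem \cite{SY}, nonnegative scalar curvature forces the ADM mass of a complete asymptotically flat manifold to be nonnegative, and to vanish only on Euclidean space. Huisken \cite{Huisken} observed that mass can be read from the isoperimetric deficit of large sets, which makes sense for continuous metrics. Antonelli, Fogagnolo, Nardulli and Pozzetta \cite{AFNP} proved quasi-local theorems of this kind for continuous metrics in dimension $3$. Here we obtain them in every dimension, for every volume, and together with their rigidity statements.

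A \emph{$C^0$-Riemannian manifold} is a smooth manifold without boundary, of dimension $n\ge2$, with a continuous metric $g$. We call $g$ \emph{flat} on an open set if each of its points has a neighborhood isometric, as a metric space, to an open subset of $\R^n$. We denote by $\delta$ the Euclidean metric, by $B_r(x)$ the Euclidean balls, with $B_r=B_r(0)$, and by $B_r^g(o)$ the balls of $g$.

\begin{definition}\label{def:approx}
Let $\kappa\in\R$. We say that \emph{$R_g\ge\kappa$ in the approximate sense} on an open set $\Omega$ if $g$ is the locally uniform limit on $\Omega$ of smooth metrics $g_j$ with $R_{g_j}\ge\kappa-\eps_j$, where $\eps_j\to0$.
\end{definition}

For $\kappa=0$ this is implied by \cite[Definition 1.1]{AFNP}. For smooth $g$ it is equivalent to $R_g\ge\kappa$ by \cite{Gromov,Bamler}.

Let $|E|$ and $P(E)$ be the volume and the perimeter of $E$. Let $\omega_n$ be the Euclidean volume of $B_1$, and let $I_n(v)=n\omega_n^{1/n}v^{(n-1)/n}$ be the Euclidean isoperimetric profile. The \emph{quasi-local isoperimetric mass} and the \emph{isoperimetric mass} are
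\[
\mql(E)=\frac{2\big(|E|-I_n^{-1}(P(E))\big)}{P(E)^{2/(n-1)}},\qquad
\miso=\sup\Big\{\limsup_j\mql(E_j):\ P(E_j)\to\infty\Big\},
\]
where the sets have finite volume and perimeter. For $n=3$ these are the quantities of \cite{AFNP}. Only their sign matters below, and $\mql(E)\ge0$ means $P(E)\le I_n(|E|)$.

\begin{definition}[{\cite[Definition 1.3]{AFNP}}]\label{def:asymptotic}
Let $(M,g)$ be complete, and let $\mathcal E$ be an unbounded component of the complement of a compact set, possibly empty. We say that $\mathcal E$ is \emph{$C^0_{\rm loc}$-asymptotic to $\R^n$} if, for all $L,\eps>0$ and all $o\in\mathcal E$ outside a compact set depending on $L$ and $\eps$, there is an embedding $F:B_L\to M$ with $F(0)=o$ and $|F^*g-\delta|\le\eps$.
\end{definition}

\begin{theorem}\label{thm:large}
Let $(M^n,g)$ be a complete $C^0$-Riemannian manifold, $n\ge2$, and let $\mathcal E$ be $C^0_{\rm loc}$-asymptotic to $\R^n$. Assume that $R_g\ge0$ in the approximate sense on $\mathcal E\setminus K$, with $K$ compact. Let $v=\omega_nr^n$ be any positive number. Then for every $o\in\mathcal E$ outside a compact set, depending on $v$, there is an open set $E\subset B^g_{3r}(o)\subset\mathcal E\setminus K$ with
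\[
|E|=v,\qquad \mql(E)\ge0 .
\]
One can achieve $\mql(E)>0$ unless $g$ is flat on $B^g_{r/2}(o)$.
\end{theorem}

Theorem 1.4 of \cite{AFNP} gives, for $n=3$, arbitrarily large sets with $\mql\ge0$. It neither prescribes their volume nor discusses equality. For small sets no asymptotic condition is needed, and any lower bound is allowed.

\begin{theorem}\label{thm:small}
There are $\gamma,C>0$, depending only on $n\ge2$, with the following property. Let $R_g\ge\kappa$ in the approximate sense on an open subset $\Omega$ of a $C^0$-Riemannian manifold, and let $o\in\Omega$. For every sufficiently small $r>0$ there is an open set $E\subset B^g_{3r}(o)$ with $|E|=\omega_nr^n$ and
\[
P(E)\le I_n(|E|)\Big(1-\frac{\kappa r^2}{2n(n+2)}+C|\kappa r^2|^{1+\gamma}\Big).
\]
\end{theorem}

The case $n=3$, $\kappa=0$, without control of the volume, is \cite[Theorem 1.5]{AFNP}. The coefficient of $\kappa r^2$ is sharp, since it is the one of the space forms. Prescribing the volume has the following consequence.

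\begin{theorem}\label{thm:existence}
Let $(M^n,g)$ be a complete noncompact $C^0$-Riemannian manifold, $n\ge2$, which is $C^0_{\rm loc}$-asymptotic to $\R^n$. Assume that $R_g\ge0$ in the approximate sense outside a compact set. Then $M$ contains an isoperimetric set of every volume $v>0$.
\end{theorem}

For $n=3$, \cite[Theorem 1.6]{AFNP} provides a sequence of large volumes and a sequence of small ones, and existence for all volumes is left there as an open problem. For smooth asymptotically flat $3$-manifolds with $R\ge0$ it is \cite[Proposition K.1]{CCE}. To our knowledge, Theorems \ref{thm:large} and \ref{thm:existence} are new for $n\ge4$ even for smooth asymptotically flat metrics.

All three results come from one local statement.

\begin{theorem}\label{thm:local}
For every $n\ge2$ there are $\eps,\gamma,C>0$ with the following property. Let $g$ be a continuous metric on $B_4\subset\R^n$ with $|g-\delta|\le\eps$. Let $R_g\ge\kappa$ in the approximate sense on $B_4$, with $|\kappa|\le\eps$. Then there is an open set $E\subset B_2$ with
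\begin{equation}\label{eq:local}
|E|=\omega_n,\qquad P(E)\le n\omega_n-\frac{\omega_n}{2(n+2)}\,\kappa+C|\kappa|^{1+\gamma}.
\end{equation}
If $\kappa=0$, one can achieve $P(E)<n\omega_n$ unless $g$ is flat on $B_1$.
\end{theorem}

\subsection{Strategy}
The proofs in \cite{AFNP} build on Shi's reverse isoperimetric inequality \cite{Shi}. They depend on the monotonicity of the Hawking mass along the inverse mean curvature flow, and so on the Gauss--Bonnet theorem. We take a different route. Let $\kappa=0$, suppose that no set of volume $\omega_n$ has perimeter less than $n\omega_n$, and run the Ricci flow $g_t$ from $g$. Assume that at some time $s$ there are coordinates in which $g_s$ is within $A=s^N$ of $\delta$ in $C^k$, for large $k$ and $N$.

First, a second variation formula produces a nearly round set whose perimeter, in the metric $g_s$, is below the Euclidean value by about $\frac12\int f(R+|\partial a|^2)$, up to errors of order $A^3$. Here $f=(1-|y|^2)/2$, and $2a$ is $g_s-\delta$ in a suitable gauge.

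Second, we follow this set back to time $0$. Because $R\ge0$ and the Einstein tensor is divergence free, its perimeter and volume change by at most $s^{1/4}$ times a similar integral over a slightly larger ball.

Comparing the two estimates for nearby centers shows that these integrals are $O(A^3)$. So the distance from flatness improves from $A$ to almost $A^{3/2}$, which is enough to restart at time $s/2$ on a slightly smaller ball. Letting $s\to0$ we find that $g$ is flat.

\subsection{Comments and comparison with related literature}
The inequality $\miso\ge0$ holds on asymptotically flat ends with no curvature assumption \cite{JLU}. This is why the quasi-local statements and the rigidity are the meaningful ones. Some asymptotic hypothesis is needed in Theorem \ref{thm:large}: for $n\ge4$, the product of a small round $2$-sphere with $\mathbb H^{n-2}$ has $R>0$ and satisfies $P(E)\ge(n-3)|E|$.

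In dimension $3$, Fogagnolo, Gatti and Pluda \cite{FGP} recently proved an isoperimetric Penrose inequality for continuous metrics, without a rigidity statement. Mazurowski and Yao \cite{MY} proved a positive mass theorem with rigidity on $\R^3$ for their harmonic mass. In all dimensions, Burkhardt-Guim \cite{BG26} proved nonnegativity of her $C^0$ mass for small perturbations of $\R^n$ with a decay rate, again without rigidity. For rigidity under fast decay see \cite{CLW}.

Several of our tools have a history. The use of the Ricci--DeTurck flow for $C^0$ scalar curvature bounds is due to Bamler \cite{Bamler} and Burkhardt-Guim \cite{BG19}. The weight $f$ is the potential that makes the Euclidean ball a critical metric in the sense of Miao and Tam \cite{MT}. Second variations of weighted total scalar curvature in a divergence-free gauge appear in \cite{FM,BM}, and in Yuan's volume comparison \cite{Yuan}. These works concern metrics close to the model in stronger norms, with boundary conditions when there is a boundary. Here no boundary condition is available, and we let the boundary move instead. Wang and Wang \cite{WW} used a first variation of the same type for small balls in $C^1$ metrics. Replacing the volume lost at infinity by a competitor, as in our proof of Theorem \ref{thm:existence}, is the argument of \cite{CCE,AFNP}.

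\subsection{The question of rigidity}
The next result answers \cite[Question 1.8]{AFNP}, which was asked for $n=3$.

\begin{theorem}\label{thm:rigidity}
Let $\Omega$ be an open subset of a $C^0$-Riemannian manifold of dimension $n\ge2$, with $R_g\ge0$ in the approximate sense on $\Omega$. If $\mql(E)\le0$ for every open set $E\Subset\Omega$, then $g$ is flat on $\Omega$.
\end{theorem}

In particular $g$ is smooth in the atlas given by the local isometries. It need not be smooth in the original atlas, as the pullback of $\delta$ by a $C^1$ diffeomorphism shows. For smooth metrics the theorem is due to Cheng \cite{Cheng} in all dimensions; see also \cite[Theorem 1.7]{AFNP}.

For the global mass we prove the following. No decay is assumed.

\begin{theorem}\label{thm:global}
For every $n\ge3$ there is $\eps>0$ with the following property. Let $g$ be a continuous metric on $\R^n$ with $|g-\delta|\le\eps$ and $R_g\ge0$ in the approximate sense. Then $\miso>0$, unless $(\R^n,g)$ is isometric to Euclidean space.
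\end{theorem}

For smooth $3$-manifolds, rigidity of $\miso$ is proved in \cite{BFM}. Unlike our other results, Theorem \ref{thm:global} needs closeness to $\delta$ on the whole manifold. We do not settle the general case.

\begin{question}
Let $(M^n,g)$, $n\ge3$, be a complete $C^0$-Riemannian manifold with $R_g\ge0$ in the approximate sense, and with $g-\delta\to0$ in a chart at infinity. Does $\miso=0$ imply that it is Euclidean space?
\end{question}

\section{Preliminaries}

\subsection{Notation and continuous metrics}
We write $B=B_1$ and $S=\partial B$, and $\nu$ for the outer Euclidean unit normal of $S$. We set
\[
f(y)=\frac{1-|y|^2}{2},\qquad f_x(y)=\max\{f(y-x),0\},\qquad\text{so that}\quad \frac12\int_Bf=\frac{\omega_n}{2(n+2)}.
\]
Coordinate derivatives are denoted by $\partial$. The norms of $C^j$, $H^j$, $L^p$ are Euclidean, and so are integrals in which no measure is indicated. Constants $C,c>0$ depend only on $n$. We fix
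\[
k=5n+30,\qquad N=100k .
\]
Later we choose small constants $\beta$, $s_0$, $\eps$, in this order, depending only on $n$. The constants $C,c$ do not depend on $s_0$ or $\eps$.

On a $C^0$-Riemannian manifold, volume and perimeter are determined by the distance, and the perimeter of a smooth domain is the area of its boundary \cite[Section 2]{AFNP}. Let $I(v)=\inf\{P(E):|E|=v\}$. The following result is proved in \cite{AFNP} in every dimension, with no curvature assumption.

\begin{theorem}[{\cite[Theorems 2.16 and A.2]{AFNP}}]\label{thm:decomposition}
Let $(M^n,g)$ be complete, noncompact and $C^0_{\rm loc}$-asymptotic to $\R^n$, and let $v>0$. Either there is an isoperimetric set of volume $v$, or there is a bounded, possibly empty, set $E$ with $|E|<v$ and $I(v)=P(E)+I_n(v-|E|)$.
\end{theorem}

\subsection{The Ricci--DeTurck flow}
The Ricci--DeTurck flow on $\R^n$ is
\begin{equation}\label{eq:RDT}
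\partial_t\hat g=-2\Ric+\Lie_W\hat g,\qquad W^l=\hat g^{ij}\Gamma_{ij}^l .
\end{equation}
Put $\Box=\partial_t-\hat g^{ij}\partial_i\partial_j$. For solutions uniformly close to $\delta$ we have $|\Box\hat g|\le C|\partial\hat g|^2$. Moreover $\Box R=2|\Ric|^2$, because $\Delta_{\hat g}+W=\hat g^{ij}\partial_i\partial_j$ on functions.

We use the following existence result \cite{Simon}, \cite[Theorem 4.3]{KL}. Let $\eps$ be small, and let the initial metric be smooth, equal to $\delta$ outside a compact set, and within $2\eps$ of $\delta$. Then \eqref{eq:RDT} has a smooth solution on $\R^n\times[0,\infty)$ with
\begin{equation}\label{eq:smoothing}
|\partial^j(\hat g_t-\delta)|\le C_j\,\eps\, t^{-j/2}\qquad\text{for all } j\ge0,\ t>0 .
\end{equation}

\begin{definition}
An \emph{$(\eps,\kappa)$-flow from $g$} is a smooth solution $(\hat g_t)_{t>0}$ of \eqref{eq:RDT} on $\R^n$ that satisfies \eqref{eq:smoothing}, converges to $g$ uniformly on $B_2$ as $t\to0$, and obeys
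\begin{equation}\label{eq:Rlower}
R_{\hat g_t}\ge\kappa-Ct^{3N}\qquad\text{on }B_2\times(0,1].
\end{equation}
\end{definition}

\begin{lemma}\label{lem:flow}
Under the hypotheses of Theorem \ref{thm:local} there is an $(\eps,\kappa)$-flow from $g$. Under the hypotheses of Theorem \ref{thm:global} there is a solution with \eqref{eq:smoothing} and $R\ge0$ that converges to $g$ locally uniformly on $\R^n$ as $t\to0$.
\end{lemma}

\begin{proof}
Take $g_j$ as in Definition \ref{def:approx}, and interpolate it with $\delta$ by a cutoff function. In the first case the cutoff equals $1$ near $\overline B_3$. In the second case it equals $1$ on balls whose radii diverge slowly. By \eqref{eq:smoothing}, the flows $\hat g_j$ from these metrics subconverge smoothly for $t>0$ to a solution $\hat g$ satisfying \eqref{eq:smoothing}.

Fix $y_0$ and let $u=|\hat g_j-g(y_0)|^2$. For small $\eps$ we have $u\le1$ and $\Box u\le0$. By the maximum principle, on $B_\varrho(y_0)$,
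\[
u\le\sup_{B_\varrho(y_0)}u(\cdot,0)+\varrho^{-2}\big(|y-y_0|^2+4nt\big).
\]
Letting $j\to\infty$, then $t\to0$, then $\varrho\to0$, we get the convergence to $g$.

Now let $u=R_{\hat g_j}-\kappa+\eps_j$. Then $\Box u\ge0$, $u\ge-C/t$ for $t\le1$, and $u\ge0$ on $\overline B_3$ at $t=0$. Put $z=9-|y|^2$ and $w=t^{3N}z^{-6N-2}$. For small $c$ we have $\Box w\ge0$ on $\{z>0,\ 0<t<cz^2\}$, and $w=c^{3N+1}/t$ where $t=cz^2$. The maximum principle gives $u\ge-Cw$ on this region. This proves \eqref{eq:Rlower} for $t<25c$, and for the other times it follows from $u\ge-C/t$.

In the second case we can apply \eqref{eq:Rlower} after rescaling by any factor $L$. This gives $R\ge-CL^{-2}(t/L^2)^{3N}$ on $B_{2L}\times(0,L^2]$, and we let $L\to\infty$.
\end{proof}

Given an $(\eps,\kappa)$-flow, define diffeomorphisms by $\partial_t\varphi_t=-W\circ\varphi_t$ and $\varphi_{s_0}=\mathrm{id}$. Then $g_t=\varphi_t^*\hat g_t$ solves the Ricci flow $\partial_tg_t=-2\Ric$. By \eqref{eq:smoothing}, for $0<t\le s_0$,
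\begin{equation}\label{eq:Shi}
|\varphi_t-\mathrm{id}|\le C\eps,\qquad|\nabla^j\Rm|_{g_t}\le C_j\,\eps\, t^{-1-j/2}.
\end{equation}

\section{Perimeter and volume of almost Euclidean balls}

We work with the functional
\[
\mathcal D_g(E)=P_g(E)-(n-1)|E|_g ,
\]
for which $B$ is a critical point when $g=\delta$, with $\mathcal D_\delta(B)=\omega_n$.

\subsection{A coercive second variation}
Let $h$ be a smooth symmetric $2$-tensor on $\overline B$. By Lemma \ref{lem:gauge} there is a vector field $X$ such that $a=\frac12(h+\Lie_X\delta)$ satisfies
\begin{equation}\label{eq:gauge}
\dv a=0\ \text{ in }B,\qquad a\nu=0\ \text{ on }S .
\end{equation}
We call $a$ the \emph{reduced part} of $h$ on $B$. The same terminology applies to any unit ball.

\begin{proposition}\label{prop:second}
There are $c,C_0,C>0$ with the following property. Let $0<d\le1/2$, and let $g=\delta+h$ be a smooth metric on $\overline B_{1+d}$ with $\|h\|_{C^k}\le A\le cd$. Let $a$ be the reduced part of $h$ on $B$, and $\mu_0=\int_{B_{1+d}}|R_g|$. Then there is a continuous family of smooth embeddings $\Psi_\sigma:\overline B\to B_{1+d/2}$, $|\sigma|\le C_0A$, such that the sets $\Omega_\sigma=\Psi_\sigma(B)$ satisfy:
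\begin{enumerate}
\item $\big||\Omega_\sigma|_g-\omega_n-n\omega_n\sigma\big|\le C(\|a\|_{H^1}+A^2)$, and $\pm(|\Omega_{\pm C_0A}|_g-\omega_n)\ge A$;
\item $\|\Psi_\sigma^*g-\delta\|_{C^1}\le CA$, and $\|\Psi_\sigma^*g-\delta\|_{H^1}\le C(\|a\|_{H^1}+|\sigma|+A^2)$;
\item $\displaystyle\mathcal D_g(\Omega_\sigma)\le\omega_n-\frac12\int_Bf\,\big(R_g+|\partial a|^2\big)+CA(\mu_0+A^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:gauge} and the Sobolev embedding, $X$ extends smoothly to $B_2$ with $\|X\|_{C^5}\le CA$. This extends $a$ as well. Let $\Psi=\mathrm{id}+X$, $\tilde g=\Psi^*g$ and $\tau=\tr a$. On $B_{1+d/4}$ we have
\[
\|\tilde g-\delta\|_{C^3}\le CA,\qquad\|\tilde g-e^{2a}\|_{C^2}\le CA^2,
\]
where $e^{2a}$ is the matrix exponential.

\emph{Step 1: the coordinate ball.} The functional $\mathcal F(g')=\mathcal D_{g'}(B)+\frac12\int_BfR_{g'}$ is smooth near $\delta$ in $C^2(\overline B)$. Its differential at $\delta$ in a direction $b$ is
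\[
\frac12\int_S\big(\tr b-b(\nu,\nu)\big)-\frac{n-1}2\int_B\tr b+\frac12\int_Bf\,(\dv\dv b-\Delta\tr b).
\]
This vanishes, by two integrations by parts. Hence $\mathcal F(\tilde g)=\mathcal F(e^{2a})+O(A^3)$, and the expansion of $\mathcal F(e^{2a})$ has no linear term.

The scalar curvature of $\delta+b$ is, up to cubic terms,
\begin{multline*}
\dv\dv b-\Delta\tr b+b_{ij}\big(\Delta b_{ij}+\partial_i\partial_j\tr b-2\partial_i\partial_lb_{lj}\big)\\
+\tfrac34|\partial b|^2-\tfrac12\partial_lb_{ij}\partial_ib_{jl}-|\dv b|^2+\dv b\cdot\partial\tr b-\tfrac14|\partial\tr b|^2 .
\end{multline*}
Insert $b=2a+2a^2$. Since $\dv a=0$, we have $\dv\dv(a^2)=\partial_la_{ij}\partial_ia_{jl}$, and we obtain
\begin{equation}\label{eq:Rexp}
R_{e^{2a}}=-2\Delta\tau-|\partial a|^2-|\partial\tau|^2+4a_{ij}\partial_i\partial_j\tau+O(A^3)\qquad\text{in }B.
\end{equation}
By \eqref{eq:gauge},
\[
\int_Bf\,a_{ij}\partial_i\partial_j\tau=\int_Ba_{ij}y_i\partial_j\tau=-\int_B\tau^2 .
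\]
In the metric $e^{2a}$ the volume of $B$ is $\int_Be^\tau$. Its perimeter is $\int_Se^\tau$, because $a\nu=0$. Collecting the quadratic terms gives
\begin{equation}\label{eq:step1}
\mathcal F(\tilde g)=\omega_n+\frac12\Big(\int_S\tau^2-(n+3)\int_B\tau^2-\int_Bf|\partial\tau|^2-\int_Bf|\partial a|^2\Big)+O(A^3).
\end{equation}

\emph{Step 2: moving the boundary.} For $\|u\|_{C^2(S)}=O(A)$, let $D_u$ be the domain bounded by the radial graph of $1+u$. We claim that
\begin{equation}\label{eq:step2}
\mathcal D_{\tilde g}(D_u)-\mathcal D_{\tilde g}(B)=\int_Su\,(\partial_\nu\tau-\tau)+\frac12\int_S\big(|\nabla^Su|^2-(n-1)u^2\big)+O(A^3).
\end{equation}
The left-hand side vanishes for $u=0$, and it has no linear term in $u$ when $\tilde g=\delta$. The last integral is the Euclidean second variation. It remains to compute the term that is bilinear in $a$ and $u$.

To first order in $a$, the volume element is multiplied by $1+\tau$. The area element of a hypersurface with Euclidean unit normal $\xi$ is multiplied by $1+\tau-a(\xi,\xi)$. Since $a\nu=0$ on $S$, the variation of $\xi$ does not contribute, and the bilinear term is
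\[
\int_Su\big(\partial_\nu\tau-(\partial_\nu a)(\nu,\nu)\big).
\]
The vector field $ay$ vanishes on $S$ and has divergence $\tau$. Thus $(\partial_\nu a)(\nu,\nu)=\tau$ on $S$, which proves \eqref{eq:step2}.

Adding \eqref{eq:step1} and \eqref{eq:step2} gives
\begin{equation}\label{eq:sum}
\mathcal D_{\tilde g}(D_u)+\frac12\int_Bf\big(R_{\tilde g}+|\partial a|^2\big)=\omega_n+\frac12Q(\tau,u)+O(A^3),
\end{equation}
where
\[
Q(\tau,u)=\int_S\tau^2-(n+3)\int_B\tau^2-\int_Bf|\partial\tau|^2+\int_S\big(2u(\partial_\nu\tau-\tau)+|\nabla^Su|^2-(n-1)u^2\big).
\]

\emph{Step 3: the choice of $u$.} Let $p$ be the harmonic function equal to $\tau$ on $S$. Write $p=\sum_{\ell\ge0}p_\ell$ with $p_\ell$ homogeneous of degree $\ell$, and set
\[
U(y)=-\int_0^1p(ty)\,t^{n-2}\de t=-\sum_\ell\frac{p_\ell(y)}{\ell+n-1}.
\]
The first formula gives $\|U\|_{C^3(\overline B)}\le CA$. The second gives $\|U\|_{H^2(B)}\le C\|p\|_{H^1}\le C\|a\|_{H^1}$. We have
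\[
\int_Sp_\ell^2=(2\ell+n)\int_Bp_\ell^2,\qquad\int_Bf|\partial p_\ell|^2=\ell\int_Bp_\ell^2,
\]
and $-\Delta_S-(n-1)$ acts on $p_\ell|_S$ as multiplication by $(\ell-1)(\ell+n-1)$. Therefore
\begin{equation}\label{eq:sign}
Q(p,U)=\sum_\ell\Big(\ell-3-\frac{(\ell-1)(2\ell+n)}{\ell+n-1}\Big)\int_Bp_\ell^2\le0 .
\end{equation}
Indeed, the coefficient is at most $-2$ for $\ell\ge1$, and it equals $-3+\frac n{n-1}$ for $\ell=0$. Since $(n-1)\int_SU=-\int_Sp$ and $\int_S\partial_\nu p=0$, for a constant $\sigma$ we have
\[
Q(p,U+\sigma)=Q(p,U)-(n-1)n\omega_n\sigma^2\le0 .
\]

Now let $w=\tau-p$, which vanishes on $S$. Green's representation formula and \eqref{eq:Rexp} give
\[
\|w\|_{L^1(B)}+\|\partial_\nu w\|_{L^1(S)}\le C\|\Delta\tau\|_{L^1(B)}\le C(\mu_0+A^2).
\]
Also $\int_Bf|\partial\tau|^2\ge\int_Bf|\partial p|^2+2\int_Bw\,y\cdot\partial p$. Hence, for $|\sigma|=O(A)$,
\[
Q(\tau,U+\sigma)\le Q(p,U+\sigma)+CA(\mu_0+A^2)\le CA(\mu_0+A^2).
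\]

\emph{Step 4: conclusion.} Define $\Psi_\sigma(y)=\Psi\big((1+U(y)+\sigma)y\big)$, so that $\Omega_\sigma=\Psi(D_{U+\sigma})$. A change of variables gives $\int_BfR_{\tilde g}=\int_BfR_g+O(A\mu_0)$. So (3) follows from \eqref{eq:sum} and Step 3. Moreover
\[
|\Omega_\sigma|_g=\omega_n+\int_B\tau+\int_S(U+\sigma)+O(A^2),\qquad
\Psi_\sigma^*g=\delta+2a+\Lie_{(U+\sigma)y}\delta+O(A^2),
\]
where the second identity holds in $C^1$. These give (1) and (2), if we first choose $C_0$ large and then $c$ small.
\end{proof}

\subsection{Estimates along the Ricci flow}
In this subsection $0<s\le s_0$, $d=s^{1/40}$ and $\eta\ge s^{3N}$. We consider a Ricci flow $(g_t)_{t\in(0,s]}$ on $\overline B_{1+d}$ with
\begin{equation}\label{eq:setting}
\|g_s-\delta\|_{C^1}\le\tfrac12,\qquad|\Rm|\le\frac{C\eps}t,\qquad|\nabla\Rm|\le\frac C{t^{3/2}},\qquad R\ge-C\eta .
\end{equation}
We denote its volume and area elements by $\mathrm dv_t$ and $\mathrm d\Sigma_t$, and we set
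\[
\mu=\int_{B_{1+d}}|R_{g_s}|+\eta,\qquad\theta(t)=(t/s)^\beta .
\]
We take $\eps$ so small that $|R|\le\beta/(2t)$ and $\frac12\theta\delta\le g_t\le2\theta^{-1}\delta$.

The symbol $\Lambda$ stands for a factor $C(s/t)^{C'\beta}$, where $C'$ depends only on $n$ and not on $\beta$. It may change from line to line. It does so finitely many times, and we fix $\beta$ so that every exponent $C'\beta$ is at most $1/8$. Thus passing between $g_t$ and $\delta$ in a norm or in a measure costs a factor $\Lambda$. Since $|\partial_t\Gamma|\le C|\nabla\Ric|$, the Christoffel symbols satisfy
\begin{equation}\label{eq:Gamma}
|\Gamma(g_t)|\le\Lambda t^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:energy}
If $s_0$ is small, then
\[
\int_{B_{1+d/2}}|R|\de v_t\le\Lambda\mu\quad\text{for all }t\le s,\qquad
\int_0^s\theta\int_{B_{1+d/2}}\big(|\Ric|^2+t|\nabla\Ric|^2\big)\de v_t\de t\le C\mu .
\]
\end{lemma}

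\begin{proof}
Take a cutoff $0\le\zeta\le1$ supported in $B_{1+d}$, equal to $1$ on $B_{1+d/2}$, with $|\partial^j\zeta|\le Cd^{-j}$ for $j\le2$. Let $\chi=\zeta^{m}$ with $m=50N$. By \eqref{eq:Gamma} and $d\ge t^{1/40}$ we have $|\Delta_{g_t}\chi|\le Ct^{-3/4}\zeta^{m-2}$. Distinguishing whether $\zeta\ge t^{1/16}$ or not, we get
\[
|\Delta_{g_t}\chi|\le\frac\beta{2t}\chi+Ct^{3N+4}.
\]
Let $\mathcal M=\int\chi R\de v_t$ and $\mathcal N=\int\chi|\Ric|^2\de v_t$. The volume of $B_{1+d}$ at time $t$ is at most $C\theta^{-1/2}$, so $\int\chi|R|\de v_t\le\mathcal M+C\eta\theta^{-1/2}$. From $\partial_tR=\Delta R+2|\Ric|^2$ we obtain
\[
\mathcal M'=\int\big(R\Delta\chi+2\chi|\Ric|^2-\chi R^2\big)\de v_t\ge2\mathcal N-\frac\beta t\int\chi|R|\de v_t-Ct^{3N}.
\]
Hence $(\theta\mathcal M)'\ge2\theta\mathcal N-C\eta\,\theta^{1/2}/t$. Integrating from $t$ to $s$ gives
\[
\theta(t)\int\chi|R|\de v_t+2\int_t^s\theta\mathcal N\le C\mu .
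\]
Next, $\partial_t|\Ric|^2\le\Delta|\Ric|^2-2|\nabla\Ric|^2+C|\Rm||\Ric|^2$ yields
\[
(t\theta\mathcal N)'\le-2t\theta\int\chi|\nabla\Ric|^2\de v_t+C\theta\mathcal N+Ct^{3N}.
\]
As $\theta\mathcal N$ is integrable, $t\theta\mathcal N\to0$ along some sequence $t\to0$. Integrating from these times to $s$ completes the proof.
\end{proof}

The first variation of area involves $\Ric$, whose size is only $\sqrt\mu$. The point of the next lemma is that the total change of area is nevertheless linear in $\mu$.

\begin{lemma}\label{lem:area}
Let $\Psi:\overline B\to B_{1+d/2}$ be a smooth embedding with $\|\Psi^*g_s-\delta\|_{C^1}\le1/2$, and let $\Omega=\Psi(B)$. Then for every $t\in(0,s)$,
\[
\big||\Omega|_{g_t}-|\Omega|_{g_s}\big|\le Cs\mu,\qquad
\big|P_{g_t}(\Omega)-P_{g_s}(\Omega)\big|\le Cs^{1/4}\big(\mu+\|\Psi^*g_s-\delta\|_{H^1}^2\big).
\]
\end{lemma}

\begin{proof}
Pull the flow back by $\Psi$. Then $\Omega=B$, and \eqref{eq:setting}, \eqref{eq:Gamma} and the conclusions of Lemma \ref{lem:energy} hold on $B$. The volume estimate follows from $\partial_t\,\mathrm dv_t=-R\de v_t$.

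Let $T=\Ric-\frac12Rg_t$, and let $\nu_t$ be the $g_t$-unit outer normal of $S$. Then
\begin{equation}\label{eq:dP}
\frac{\mathrm d}{\mathrm dt}P_{g_t}(B)=-\frac12\int_SR\de\Sigma_t+\int_ST(\nu_t,\nu_t)\de\Sigma_t .
\end{equation}

\emph{The first term.} Fix $t_1\le s$ and put $\ell=\sqrt{t_1}$. Let $\psi(y)=\ell\,\phi((1-|y|)/\ell)$, where $\phi\ge0$ is a fixed smooth function with $\phi(z)=z$ near $0$, constant for $z\ge1$. For $t\in[t_1/2,t_1]$ we have $0\le\psi\le C\ell$ and $|\Delta_{g_t}\psi|\le\Lambda/\ell$ in $B$. On $S$ we have $\psi=0$ and $\Lambda^{-1}\le|\nabla\psi|\le\Lambda$. Green's formula gives
\[
\int_SR\,|\nabla\psi|\de\Sigma_t=\frac{\mathrm d}{\mathrm dt}\int_B\psi R\de v_t-\int_B\big(R\Delta\psi+2\psi|\Ric|^2-\psi R^2\big)\de v_t .
\]
Integrate over $[t_1/2,t_1]$, and use Lemma \ref{lem:energy} with $R^2\le|R|/t$ and $|R|\le R+C\mu$. This gives $\int_{t_1/2}^{t_1}\int_S|R|\de\Sigma_t\de t\le\Lambda(t_1)\sqrt{t_1}\,\mu$. Summing over $t_1=2^{-j}s$,
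\begin{equation}\label{eq:traceR}
\int_0^s\int_S|R|\de\Sigma_t\de t\le C\sqrt s\,\mu .
\end{equation}

\emph{The second term.} The position vector field $y$ satisfies $\Lie_yg_t=2g_t+y^i\partial_ig_t$. By the contracted Bianchi identity,
\[
\int_ST(\nu_t,y)\de\Sigma_t=\frac12\int_B\langle T,\Lie_yg_t\rangle\de v_t=\frac{2-n}2\int_BR\de v_t+\frac12\int_B\langle T,y^i\partial_ig_t\rangle\de v_t .
\]
On $S$ we have $|\nu_t-y|\le\Lambda|g_t-\delta|$. By the trace inequality for $g_t-\delta$,
\begin{equation}\label{eq:Tnn}
\Big|\int_ST(\nu_t,\nu_t)\de\Sigma_t\Big|\le\Lambda\mu+\Lambda\big(\|\Ric\|_{L^2(B)}+\|\Ric\|_{L^2(S)}\big)\|g_t-\delta\|_{H^1(B)} .
\end{equation}
Let $q(t)^2=\int_B(|\Ric|^2+t|\nabla\Ric|^2)\de v_t$, so that $\int_0^s\theta q^2\le C\mu$. By \eqref{eq:Gamma},
\[
\|\Ric\|_{L^2(B)}\le\Lambda q,\qquad\|\Ric\|_{H^1(B)}\le\Lambda t^{-1/2}q .
\]
The inequality $\|\cdot\|^2_{L^2(S)}\le C\|\cdot\|_{L^2(B)}\|\cdot\|_{H^1(B)}$ then gives $\|\Ric\|_{L^2(S)}\le\Lambda t^{-1/4}q$. By the Cauchy--Schwarz inequality in time,
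\begin{gather*}
\|g_t-\delta\|_{H^1}\le\|g_s-\delta\|_{H^1}+2\int_t^s\|\Ric\|_{H^1}\le\|g_s-\delta\|_{H^1}+\Lambda\sqrt\mu,\\
\int_0^s\Lambda t^{-1/4}q\de t\le Cs^{1/4}\sqrt\mu .
\end{gather*}
So the integral of \eqref{eq:Tnn} over $(0,s)$ is at most $Cs^{1/4}(\mu+\|g_s-\delta\|_{H^1}^2)$. Together with \eqref{eq:dP} and \eqref{eq:traceR}, this proves the lemma.
\end{proof}

\section{Proof of the main results}

\subsection{Improvement of flatness}
Fix an $(\eps,\kappa)$-flow from $g$, with $|\kappa|\le\eps$, and the Ricci flow $g_t=\varphi_t^*\hat g_t$. Define
\[
\Theta=\inf\big\{P_g(E):E\subset B_2\text{ open},\ |E|_g=\omega_n\big\}-n\omega_n+\frac{\omega_n}{2(n+2)}\kappa,
\]
and $\Theta_\pm=\max\{\pm\Theta,0\}$. For $s\le s_0$ and $\rho\le3/2$, an \emph{$(s,\rho)$-chart} is a smooth embedding $\Phi:\overline B_\rho\to\R^n$ with
\[
\Phi(0)=0,\qquad\|\Phi^*g_s-\delta\|_{C^k}\le s^N .
\]
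For such a chart, $\varphi_s\circ\Phi$ pulls $\hat g_s$ back to an almost Euclidean metric, so it is $1.1$-Lipschitz. By \eqref{eq:Shi}, the image of $\varphi_t\circ\Phi$ lies in $B_2$ for all $t\le s$. Hence \eqref{eq:Rlower} holds for $\Phi^*g_t$.

\begin{proposition}\label{prop:improve}
There is $K=K(n)$ such that the following holds for small $s_0$ and $\eps$. Let $\Phi$ be an $(s,\rho)$-chart with $\rho\ge5/4$, and assume that $|\kappa|+\Theta_-\le s^{3N-1}$. Then
\begin{equation}\label{eq:quant}
\Theta_++\int_{B_{1/2}}|R_{\Phi^*g_s}-\kappa|\le C\mathsf e,\qquad\text{where }\ \mathsf e=\Theta_-+s^{1/4}|\kappa|+s^{3N},
\end{equation}
and there is an $(s/2,\rho-Ks^{1/40})$-chart.
\end{proposition}

\begin{proof}
We write $g_t$ for $\Phi^*g_t$. Put $A=s^N$, $d=s^{1/40}$, $\eta=|\kappa|+s^{3N}$ and $h=g_s-\delta$. For $|x|\le\rho-1-d$, let $a_x$ be the reduced part of $h$ on $B_1(x)$, and set
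\[
\mathcal G_x=\int f_x\big(|\partial a_x|^2+|R_{g_s}-\kappa|\big),\qquad\mu_x=\int_{B_{1+d}(x)}|R_{g_s}|+\eta .
\]
Both quantities are at most $CA$. The hypotheses \eqref{eq:setting} hold on $\overline B_{1+d}(x)$.

\emph{Step 1: testing with one set.} We show that
\begin{equation}\label{eq:oneball}
\Theta+\tfrac12\mathcal G_x\le Cs^{1/4}\big(\mu_x+\|a_x\|_{H^1}^2\big)+Cs^{3N}.
\end{equation}
Let $\Psi_\sigma$ and $\Omega_\sigma$ be given by Proposition \ref{prop:second} for $g_s$, with center $x$. By Lemma \ref{lem:area}, the volumes of $\Omega_\sigma$ at times $t$ and $s$ differ by at most $Cs\mu_x\le A/2$.

Consider the open set $\varphi_t(\Phi(\Omega_\sigma))\subset B_2$. Its volume and perimeter in the metric $\hat g_t$ are those of $\Omega_\sigma$ in the metric $g_t$, and $\hat g_t\to g$ uniformly on $B_2$. By Proposition \ref{prop:second}(1) and continuity, for small $t$ there is $\sigma=\sigma(t)$ for which this set has $g$-volume exactly $\omega_n$. The definition of $\Theta$ gives, as $t\to0$,
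\[
|\Omega_\sigma|_{g_t}=\omega_n+o(1),\qquad\mathcal D_{g_t}(\Omega_\sigma)\ge\omega_n-\frac\kappa2\int f_x+\Theta-o(1).
\]
The first relation and Proposition \ref{prop:second}(1) imply $|\sigma|\le C(\|a_x\|_{H^1}+\mu_x+A^2)+o(1)$. By Proposition \ref{prop:second}(2),
\[
\|\Psi_\sigma^*g_s-\delta\|^2_{H^1}\le C\big(\|a_x\|^2_{H^1}+\mu_x\big)+o(1).
\]
Lemma \ref{lem:area} and Proposition \ref{prop:second}(3) now yield
\[
\mathcal D_{g_t}(\Omega_\sigma)\le\omega_n-\frac12\int f_x\big(R_{g_s}+|\partial a_x|^2\big)+Cs^{1/4}\big(\mu_x+\|a_x\|^2_{H^1}\big)+CA^3+o(1).
\]
By \eqref{eq:Rlower}, $R_{g_s}-\kappa\ge|R_{g_s}-\kappa|-Cs^{3N}$. Comparing the two bounds for $\mathcal D_{g_t}(\Omega_\sigma)$ and letting $t\to0$ proves \eqref{eq:oneball}.

\emph{Step 2: moving the center.} Let $\mathcal G(r)=\sup_{|x|\le r}\mathcal G_x$ and $d'=4\sqrt n\,d$. By Lemma \ref{lem:patch}, whenever $|x|+d'\le\rho-1-d$,
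\begin{equation}\label{eq:neighbors}
\mu_x+\|a_x\|_{H^1}^2\le Cd^{-5}\,\mathcal G(|x|+d')+C\eta .
\end{equation}
For $\mu_x$ we used the covering in that lemma, together with $f_{x'}\ge d/2$ on $B_{1-d}(x')$. Since $s^{1/4}d^{-5}=s^{1/8}$, \eqref{eq:oneball} gives, for small $s_0$,
\[
\Theta_++\mathcal G(r)\le s^{1/10}\,\mathcal G(r+d')+C\mathsf e .
\]
Iterate this $30N$ times and use $\mathcal G\le1$. We find
\[
\Theta_++\mathcal G(\rho-1-K_1d)\le C\mathsf e,\qquad K_1=1+120\sqrt n\,N,
\]
where $\rho-1-K_1d>0$ for small $s_0$. Taking the center $x=0$ gives \eqref{eq:quant}. Moreover $\mathsf e\le2s^{3N-1}$. So, with $K_2=K_1+4\sqrt n$, \eqref{eq:neighbors} gives
\begin{equation}\label{eq:improved}
\mu_x+\|a_x\|_{H^1}^2\le s^{3N-2}\qquad\text{for }|x|\le\rho-1-K_2d .
\end{equation}

\emph{Step 3: the curvature at time $s/2$.} Fix $x$ as in \eqref{eq:improved}, and let $b$ be either $a_x$ or $g_{s/2}-g_s$. We claim that, on $B_1(x)$,
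\[
\|b\|_{L^2}\le Cs^{3N/2-1},\qquad\|b\|_{H^k}\le Cs^{-k/2}.
\]
For $a_x$ this follows from \eqref{eq:improved} and Lemma \ref{lem:gauge}. For $g_{s/2}-g_s=2\int_{s/2}^s\Ric$, the first bound follows from \eqref{eq:improved} and Lemma \ref{lem:energy}. The second follows by differentiating $\partial_tg=-2\Ric$ in space, using \eqref{eq:Shi} and Gronwall's lemma inductively on $[s/2,s]$, and starting from $\|h\|_{C^k}\le1$.

Since $k/10=n/2+3$ and $N=100k$, interpolation gives
\[
\|b\|_{C^2}\le C\|b\|_{L^2}^{9/10}\|b\|_{H^k}^{1/10}\le Cs^{4N/3}.
\]
The linearization of $\Rm$ at $\delta$ vanishes on $\Lie_X\delta$. Hence $|\Rm(g_s)|\le C\|a_x\|_{C^2}+CA^2$ on $B_1(x)$. The balls $B_1(x)$ cover $B_{\rho-K_2d}$, so
\[
|\Rm(g_{s/2})|\le Cs^{4N/3},\qquad\|g_{s/2}-\delta\|_{C^2}\le2s^N\qquad\text{on }B_{\rho-K_2d}.
\]

Let $|y|\le\rho-(K_2+1)d$. The image of $B_d(y)$ under $\varphi_{s/2}\circ\Phi$ contains the Euclidean ball of radius $\sqrt s$ around the image of $y$. On that ball the components of $\Rm(\hat g_{s/2})$ are $O(s^{4N/3})$. By \eqref{eq:smoothing}, their derivatives of order $J=100k$ are $O(s^{-1-J/2})$. Interpolating between these sup norms, and using \eqref{eq:smoothing} to pass to covariant derivatives, we get
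\[
|\nabla^j\Rm(g_{s/2})|(y)\le Cs^{-1-k/2}\big(s^{4N/3}\big)^{99/100}\le s^{5N/4}\qquad\text{for }0\le j\le k .
\]
Lemma \ref{lem:normal} provides an embedding $\Xi$ of $\overline B_{\rho-(K_2+2)d}$, fixing $0$, with
\[
\|\Xi^*g_{s/2}-\delta\|_{C^k}\le Cs^{5N/4}\le(s/2)^N .
\]
Then $\Phi\circ\Xi$ is the required chart, with $K=K_2+2$.
\end{proof}

Let $s_j=2^{-j}s_0$, $\rho_0=3/2$ and $\rho_{j+1}=\rho_j-Ks_j^{1/40}$. Fix $s_0$ so small that $\rho_j\ge5/4$ for all $j$. Then fix $\eps\le s_0^{3N}$ so small that the identity is an $(s_0,\rho_0)$-chart, which is possible by \eqref{eq:smoothing}. Induction gives the following.

\begin{corollary}\label{cor:iteration}
If $|\kappa|+\Theta_-\le s_j^{3N-1}$, then there is an $(s_j,\rho_j)$-chart $\Phi_j$, and it satisfies \eqref{eq:quant} with $s=s_j$.
\end{corollary}

\subsection{Proof of the main results and consequences}

\begin{proof}[Proof of Theorem \ref{thm:local}]
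Take the flow of Lemma \ref{lem:flow}. If $\Theta<0$, then \eqref{eq:local} holds with strict inequality for some $E$. So assume $\Theta\ge0$.

Suppose $\kappa\ne0$. Let $s$ be the last $s_j$ with $|\kappa|\le s_j^{3N-1}$. Then $s\le2|\kappa|^{1/(3N-1)}$, and Corollary \ref{cor:iteration} gives
\[
\Theta\le C\big(s^{1/4}|\kappa|+s^{3N}\big)\le C|\kappa|^{1+\gamma},\qquad\gamma=\frac1{12N}.
\]
This proves \eqref{eq:local}, after doubling $C$.

Suppose $\kappa=0$. Then $\Phi_j$ exists for every $j$. The embeddings $F_j=\varphi_{s_j}\circ\Phi_j:\overline B_{5/4}\to B_2$ satisfy $F_j^*g\to\delta$ uniformly, because $\hat g_{s_j}\to g$. A curve joining $F_j(y)$ to $F_j(y')$ either stays in the image of $F_j$ or meets $F_j(\partial B_{5/4})$. So the distance $\mathsf d_g$ satisfies
\[
(1-o(1))\min\big\{|y-y'|,\ \tfrac52-|y|-|y'|\big\}\le\mathsf d_g(F_j(y),F_j(y'))\le(1+o(1))|y-y'| .
\]
A subsequence converges uniformly to a map $F$ that is injective and locally distance preserving on $B_{5/4}$. By invariance of domain, $F$ is open there.

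Every point of $B_1$ is within $g$-distance $1+C\eps$ of $F_j(0)$. Hence it lies in $F_j(B_{6/5})$ for large $j$, and so in $F(\overline B_{6/5})$. Thus $g$ is flat on $B_1$. Finally, $E=F(B_1)$ has volume $\omega_n$ and perimeter $n\omega_n$, so \eqref{eq:local} holds in this case too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
For $o\in\mathcal E$ outside a compact set we have $B^g_{5r}(o)\subset\mathcal E\setminus K$, and Definition \ref{def:asymptotic} gives an embedding $F:B_{4r}\to B^g_{5r}(o)$ with $F(0)=o$ and $|F^*g-\delta|\le\eps$. Apply Theorem \ref{thm:local}, with $\kappa=0$, to the metric $y\mapsto(F^*g)(ry)$. It remains to note that $F(B_{2r})\subset B^g_{3r}(o)$ and $F(B_r)\supset B^g_{r/2}(o)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:small} and \ref{thm:rigidity}]
Choose coordinates centered at $o\in\Omega$ with $g(0)=\delta$. For small $r$, the metric $y\mapsto g(ry)$ satisfies the hypotheses of Theorem \ref{thm:local} with lower bound $\kappa r^2$. Scaling back gives Theorem \ref{thm:small}. In the setting of Theorem \ref{thm:rigidity} the strict inequality is excluded, so $g$ is flat near $o$.
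\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
We may assume that the second alternative of Theorem \ref{thm:decomposition} holds, with a bounded set $E$. By Theorem \ref{thm:large} there is a set $E'$, at positive distance from $E$, with $|E'|=v-|E|$ and $P(E')\le I_n(v-|E|)$. Then $E\cup E'$ has volume $v$ and perimeter at most $I(v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Assume $\miso\le0$, and let $\hat g_t$ be the flow with $R\ge0$ from Lemma \ref{lem:flow}. Fix $\vartheta\in(0,1]$. For all large $r$, every set of volume $\omega_nr^n$ has perimeter at least $n\omega_nr^{n-1}-\vartheta r$. Otherwise there would be sets with diverging volume, hence diverging perimeter, and with $\mql\ge c\vartheta$.

For any $z\in\R^n$, the rescaled flow $\hat g_{r^2t}(z+ry)$ is therefore an $(\eps,0)$-flow with $\Theta_-\le\vartheta r^{2-n}$. Let $j$ be large, and let $r$ satisfy
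\begin{equation}\label{eq:range}
s_j^{3N}\le\vartheta r^{2-n}\le s_j^{3N-1}.
\end{equation}
Corollary \ref{cor:iteration} applies, with $\mathsf e\le2\vartheta r^{2-n}$. The set $\varphi_{s_j}(\Phi_j(B_{1/2}))$ contains $B_{1/4}$. Scaling back, and recalling that $z$ is arbitrary, we get at time $t=s_jr^2$
\[
t\sup_{\R^n}|\Rm(\hat g_t)|\le Cs_j,\qquad\sup_z\int_{B_{r/4}(z)}R\de v_t\le C\vartheta .
\]
For fixed $j$, the times allowed by \eqref{eq:range} form an interval whose endpoints have ratio $s_j^{-2/(n-2)}\to\infty$. The left endpoints form a diverging geometric sequence. So these intervals cover all large times. On them we have $s_j\le t^{-1/(6N)}$ and $\sqrt t\le r/4$. As $\vartheta$ is arbitrary, we conclude that
\begin{equation}\label{eq:decay}
\int_1^\infty\sup_{\R^n}R_{\hat g_t}\de t<\infty,\qquad\lim_{t\to\infty}\ \sup_z\int_{B_{\sqrt t}(z)}R\de v_t=0 .
\end{equation}

Fix $0<t_1<t_2$ and let $\chi(y)=\exp(-\sqrt{1+|y|^2/t_2})$. By \eqref{eq:smoothing}, $|\Delta\chi-W(\chi)|\le C(tt_2)^{-1/2}\chi$ for $t\le t_2$. Therefore
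\[
\frac{\mathrm d}{\mathrm dt}\int\chi R\de v_t\ge\int\big(\Delta\chi-W(\chi)-\chi R\big)R\de v_t\ge-\Big(\frac C{\sqrt{tt_2}}+\sup R\Big)\int\chi R\de v_t .
\]
By Gronwall's lemma and the first part of \eqref{eq:decay},
\[
\int\chi R\de v_{t_1}\le C_1\int\chi R\de v_{t_2},
\]
with $C_1$ independent of $t_2$. As $t_2\to\infty$, the right-hand side tends to $0$ by the second part of \eqref{eq:decay}, while $\chi$ increases to $e^{-1}$. So $R\equiv0$ for all positive times, and $\Box R=2|\Ric|^2$ gives $\Ric\equiv0$.

The metrics $\hat g_t$ are then all isometric to one another, and $|\Rm|\le C/t$ shows that they are flat. Being complete and simply connected, each $(\R^n,\hat g_t)$ is isometric to Euclidean space. The isometries are uniformly bi-Lipschitz, and we may assume that they fix the origin. As $t\to0$ they subconverge to an isometry between Euclidean space and $(\R^n,\mathsf d_g)$.
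\end{proof}

\appendix
\section{Auxiliary results}

\begin{lemma}\label{lem:gauge}
For every smooth symmetric $2$-tensor $h$ on $\overline B$ there is a smooth vector field $X$ such that $a=\frac12(h+\Lie_X\delta)$ satisfies \eqref{eq:gauge}, and $\|X\|_{H^{j+1}}\le C_j\|h\|_{H^j}$ for all $j\ge1$. Moreover, for every smooth vector field $Y$,
\begin{equation}\label{eq:best}
\|a\|_{H^1(B)}\le C\|\partial(h+\Lie_Y\delta)\|_{L^2(B)} .
\end{equation}
\end{lemma}

\begin{proof}
By Korn's inequality, $\|h+\Lie_X\delta\|_{L^2}$ has a unique minimizer $X\in H^1$ orthogonal to the Killing fields. Its Euler--Lagrange system is \eqref{eq:gauge}. This is the pure traction problem of linear elasticity, and the estimates for $X$ are its standard regularity theory \cite{ADN}, \cite[Section 6.3]{Ciarlet}.

The tensor $2a$ is the $L^2$ projection of $h$ onto the orthogonal complement of the tensors $\Lie_Y\delta$. So it does not change if we add $\Lie_Y\delta$ to $h$. Constant symmetric tensors are of this form. Hence \eqref{eq:best} follows from $\|a\|_{H^1}\le C\|h\|_{H^1}$ and the Poincar\'e inequality.
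\end{proof}

\begin{lemma}\label{lem:patch}
Let $d>0$ be small, and let $x_1,\dots,x_{2n}$ be the points $x\pm4\sqrt n\,d\,e_i$. The balls $B_{1-2d}(x_\alpha)$ cover $\overline B_{1+d}(x)$. If $h$ is smooth on the union of the balls $\overline B_1(x_\alpha)$, then its reduced parts satisfy
\[
\|a_x\|_{H^1(B_1(x))}^2\le Cd^{-5}\max_\alpha\int f_{x_\alpha}|\partial a_{x_\alpha}|^2 .
\]
\end{lemma}

\begin{proof}
Let $x=0$ and $|y|\le1+d$. Some coordinate satisfies $|y_i|\ge|y|/\sqrt n$. So, for some $\alpha$,
\[
|y-x_\alpha|^2\le|y|^2-8d|y|+16nd^2<(1-2d)^2 .
\]
This proves the covering property.

Let $D_\alpha=B_{1-d}(x_\alpha)$, and write $2a_{x_\alpha}=h+\Lie_{X_\alpha}\delta$. Set $m=\max_\alpha\|\partial a_{x_\alpha}\|_{L^2(D_\alpha)}$, so that $m^2\le2d^{-1}\max_\alpha\int f_{x_\alpha}|\partial a_{x_\alpha}|^2$. Subtract an affine field from each $X_\alpha$, so that $X_\alpha$ and $\partial X_\alpha$ have mean zero on $B_{1/2}$. This does not change $\partial(h+\Lie_{X_\alpha}\delta)$. Every vector field $Z$ satisfies
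\[
2\partial_i\partial_jZ_l=\partial_i(\Lie_Z\delta)_{jl}+\partial_j(\Lie_Z\delta)_{il}-\partial_l(\Lie_Z\delta)_{ij}.
\]
The sets $D_\alpha\cap D_{\alpha'}$ are convex and lie between $B_{1/2}$ and $B_2$. Two applications of the Poincar\'e inequality give $\|X_\alpha-X_{\alpha'}\|_{H^2(D_\alpha\cap D_{\alpha'})}\le Cm$.

Take a partition of unity $\chi_\alpha$ on $\overline B$, subordinate to the $D_\alpha$, with $|\partial^j\chi_\alpha|\le Cd^{-j}$ for $j\le2$. Let $Y=\sum\chi_\alpha X_\alpha$. On $B\cap D_{\alpha'}$ we have $Y-X_{\alpha'}=\sum\chi_\alpha(X_\alpha-X_{\alpha'})$. Hence $\|\partial(h+\Lie_Y\delta)\|_{L^2(B)}\le Cd^{-2}m$, and \eqref{eq:best} concludes the proof.
\end{proof}

\begin{lemma}\label{lem:normal}
Let $g$ be a smooth metric on $B_\rho$, $1\le\rho\le2$. Assume that $\|g-\delta\|_{C^2}\le\alpha$ and $|\nabla^j\Rm|\le\lambda$ for $0\le j\le k$, with $\alpha,\lambda>0$ small. Then there is a smooth embedding $\Xi:\overline B_{\rho-C\alpha}\to B_\rho$ with $\Xi(0)=0$ and $\|\Xi^*g-\delta\|_{C^k}\le C\lambda$.
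\end{lemma}

\begin{proof}
Let $\Xi=\exp_0\circ\,g(0)^{-1/2}$. The Christoffel symbols are $O(\alpha)$ in $C^1$. The geodesic equation and its linearization show that $\Xi$ is defined on $\overline B_{\rho-C\alpha}$ and that $\|\Xi-\mathrm{id}\|_{C^1}\le C\alpha$. So $\Xi$ is an embedding.

In these normal coordinates let $\xi$ be the radially parallel orthonormal coframe, with connection form $\omega$ and curvature form $\mathcal R$. Integrating the structure equations along rays gives
\[
\omega_y(v)=\int_0^1t\,\mathcal R_{ty}(y,v)\de t,\qquad\xi_y(v)=v+\int_0^1t\,\omega_{ty}(v)\,y\de t .
\]
The form $\mathcal R$ is a contraction of the frame components of $\Rm$ with $\xi\otimes\xi$. A partial derivative of order $j$ of these components is a sum of products. Each product contains one factor $\nabla^i\Rm$ with $i\le j$, and derivatives of $\xi$ and $\omega$ of order less than $j$. By induction on $j\le k$,
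\[
\|\xi-\mathrm dy\|_{C^j}\le C\|\omega\|_{C^j}\le C\lambda\big(1+\|\xi-\mathrm dy\|_{C^j}\big),
\]
and the last term is absorbed for small $\lambda$. Since $\Xi^*g=\sum_i\xi^i\otimes\xi^i$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II}, Comm. Pure Appl. Math. 17 (1964).
\bibitem{AFNP} G. Antonelli, M. Fogagnolo, S. Nardulli, M. Pozzetta, \emph{Positive mass and isoperimetry for continuous metrics with nonnegative scalar curvature}, arXiv:2403.15972.
\bibitem{Bamler} R. Bamler, \emph{A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. 23 (2016).
\bibitem{BFM} L. Benatti, M. Fogagnolo, L. Mazzieri, \emph{On the isoperimetric Riemannian Penrose inequality}, Comm. Pure Appl. Math. 78 (2025).
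\bibitem{BM} S. Brendle, F. C. Marques, \emph{Scalar curvature rigidity of geodesic balls in $S^n$}, J. Differential Geom. 88 (2011).
\bibitem{BG19} P. Burkhardt-Guim, \emph{Pointwise lower scalar curvature bounds for $C^0$ metrics via regularizing Ricci flow}, Geom. Funct. Anal. 29 (2019).
\bibitem{BG26} P. Burkhardt-Guim, \emph{A continuous Positive Mass Theorem for perturbations of Euclidean space}, arXiv:2609.25550.
\bibitem{CCE} A. Carlotto, O. Chodosh, M. Eichmair, \emph{Effective versions of the positive mass theorem}, Invent. Math. 206 (2016).
\bibitem{Cheng} L. Cheng, \emph{On local rigidity theorems with respect to the scalar curvature}, arXiv:2310.05011.
\bibitem{CLW} J. Chu, M.-C. Lee, J. Wan, \emph{Rigidity of positive mass theorem with fast metric decay}, arXiv:2607.17236.
\bibitem{Ciarlet} P. G. Ciarlet, \emph{Mathematical Elasticity, Vol. I}, North-Holland, 1988.
\bibitem{FM} A. Fischer, J. Marsden, \emph{Deformations of the scalar curvature}, Duke Math. J. 42 (1975).
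\bibitem{FGP} M. Fogagnolo, G. Gatti, A. Pluda, \emph{Scalar curvature, Inverse Mean Curvature Flow for continuous metrics and applications}, arXiv:2612.04138.
\bibitem{Gromov} M. Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014).
\bibitem{Huisken} G. Huisken, \emph{An isoperimetric concept for mass and quasilocal mass}, Oberwolfach Rep. 3 (2006).
\bibitem{JLU} J. Jauregui, D. Lee, R. Unger, \emph{A note on Huisken's isoperimetric mass}, arXiv:2408.08871.
\bibitem{KL} H. Koch, T. Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math. 16 (2012).
\bibitem{MY} L. Mazurowski, X. Yao, \emph{A Positive Mass Theorem for continuous metrics}, arXiv:2606.19123.
\bibitem{MT} P. Miao, L.-F. Tam, \emph{On the volume functional of compact manifolds with boundary with constant scalar curvature}, Calc. Var. Partial Differential Equations 36 (2009).
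\bibitem{SY} R. Schoen, S.-T. Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. 65 (1979).
\bibitem{Shi} Y. Shi, \emph{The isoperimetric inequality on asymptotically flat manifolds with nonnegative scalar curvature}, arXiv:1503.02350.
\bibitem{Simon} M. Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. 10 (2002).
\bibitem{WW} C. Wang, Z. Wang, \emph{Distributional scalar curvature and small ball volumes}, arXiv:2611.39757.
\bibitem{Yuan} W. Yuan, \emph{Volume comparison with respect to scalar curvature}, arXiv:1609.08849.
\end{thebibliography}

\end{document}
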